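\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, enumerate, a4wide, xcolor, hyperref}
\definecolor{darkblue}{rgb}{0,0,0.7}
\hypersetup{colorlinks=true, citecolor=darkblue, linkcolor=darkblue}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\dotprod}[2]{\langle #1, #2 \rangle}
\newcommand{\defn}[1]{\textsl{\color{darkblue} #1}}
\newcommand{\Asso}{\mathrm{Asso}}
\newcommand{\Ossa}{\overline{\mathrm{Asso}}}
\newcommand{\Perm}{\mathrm{Perm}}
\newcommand{\PP}{\mathbb{P}}
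\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\MM}{\mathsf{M}^{\to}}
\newcommand{\HT}{\mathsf{H}}
\DeclareMathOperator{\conv}{conv}

\title[Perturbed shuffles of associahedra]{Perturbed shuffles of associahedra, \\ biassociahedra, and bimultiplihedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The shuffles of F.~Chapoton and V.~Pilaud realize the multiplihedra, the constrainahedra and the step-one biassociahedra as convex polytopes, but their faces are in general only fiber products of smaller shuffles.
We show that any shuffle of associahedra, anti-associahedra and permutahedra has a realization that can be perturbed into a convex polytope whose proper faces are all Cartesian products of smaller polytopes of the same kind.
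We give two applications.
First, the perturbed shuffles of an anti-associahedron with an associahedron are convex polytopes whose facets are exactly the terms of the differential of a minimal model of the prop of bialgebras.
This proves a conjecture of M.~Markl, over any commutative ring.
Second, adding a point as a third factor gives convex bimultiplihedra, which play the same role for morphisms of bialgebras.

\medskip
\noindent
\textsc{msc classes.} 52B11, 52B12, 18M85, 16T10
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The \defn{associahedra}~\cite{Stasheff} turn the axioms of $A_\infty$ algebras into geometry: there is one operation for each polytope, and its boundary has one term for each facet.
This dictionary works because every face is a Cartesian product of associahedra, one for each vertex of a tree, and thus stands for a single composition of operations.
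The goal of this paper is to obtain the same dictionary, with convex polytopes, for bialgebras and for their morphisms.

The \defn{prop of bialgebras} (without unit or counit) has a minimal model in characteristic zero~\cite{Markl-resolution, MarklVoronov}.
It is the free prop~$\M$ with one generator~$\xi^m_n$ of degree~$m+n-3$, with $m$~outputs and $n$~inputs, for all~$m, n \ge 1$ such that~$m+n \ge 3$.
Its differential~$\partial$ is produced by an inductive argument which involves choices.
After computing the first terms, M.~Markl made the following conjecture.

\begin{conjecture*}[{\cite[Conj.~31]{Markl-resolution}}]
There are convex polytopes~$B^m_n$ of dimension~$m+n-3$ such that~$\partial \xi^m_n$ is the sum of the facets of~$B^m_n$.
\end{conjecture*}

He added that~$B^1_n$ and~$B^n_1$ should be associahedra, and observed that~$B^2_3$ is a heptagon.
S.~Saneblidze and R.~Umble constructed \defn{biassociahedra} and \defn{bimultiplihedra} governing bialgebras up to homotopy and their morphisms~\cite{SU-matrads, SU-morphisms, SU-framed}; see~\cite{Markl-brackets} for the resulting integrality of the model.
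These objects are cell complexes, and to our knowledge they have no known convex realization beyond small dimensions.
The simpler \defn{step-one biassociahedra} of~\cite{Markl-biassociahedron} were realized as manifolds with corners in~\cite{MerkulovWillwacher}.

The closest convex result is due to F.~Chapoton and V.~Pilaud~\cite{ChapotonPilaud}.
They introduced the \defn{shuffle} of deformed permutahedra, and proved that the multiplihedra, the constrainahedra and the step-one biassociahedra are shuffles of permutahedra, associahedra and anti-associahedra.
As they explain, the facets of a step-one biassociahedron are in general fiber products rather than products, so that they do not correspond to compositions of operations, and they leave aside the axioms of bialgebras up to homotopy.
For instance, the shuffle gives a hexagon where the conjecture requires a heptagon.
Fiber products also appear in the facets of the $2$-associahedra, whose polytopality was recently announced in~\cite{BackmanBottmanPoliakova}.

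Our main result removes the fiber products while preserving convexity, for any number of factors.
Since a permutahedron is a shuffle of points, it covers the three families of~\cite{ChapotonPilaud}.

\begin{theorem}
\label{thm:main}
To any shuffle~$\QQ$ of associahedra, anti-associahedra and points of~$\R^1$, one can associate a combinatorial type of convex polytopes of the same dimension, the \defn{perturbed shuffle} of~$\QQ$, with the following properties.
\begin{enumerate}
\item Its faces are indexed by directed acyclic graphs, in which each vertex~$v$ carries a shuffle~$\QQ_v$ of the same kind.
\item It has rational realizations in which the face of any such graph is affinely isomorphic to a Cartesian product, over its vertices~$v$, of perturbed shuffles of the~$\QQ_v$.
\item These realizations can be chosen arbitrarily close to a polytope combinatorially equivalent~to~$\QQ$.
\end{enumerate}
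\end{theorem}

The case of two opposite associahedra settles the conjecture.

\begin{theorem}
\label{thm:bialgebras}
Let~$\BB^m_n$ be the perturbed shuffle of~$\Ossa(m-1) \star \Asso(n-1)$, a convex polytope of dimension~$m+n-3$.
Its faces~$\FF$ are labeled by pairwise distinct monomials~$[\FF]$ of~$\M$, and
\[
\partial \xi^m_n := \sum_{\FF \text{ facet of } \BB^m_n} \pm [\FF],
\]
with the incidence signs, defines a differential on~$\M$.
Over any commutative ring, the homology of~$(\M, \partial)$ is the prop of bialgebras, concentrated in degree~$0$, and all terms of~$\partial \xi^m_n$ are decomposable.
Moreover, $\BB^1_n$ and~$\BB^n_1$ are associahedra.
\end{theorem}

One more factor takes care of morphisms.

\begin{theorem}
\label{thm:morphisms}
For~$m, n \ge 1$, let~$\JJ^m_n$ be the perturbed shuffle of~$\Ossa(m-1) \star \Asso(n-1) \star \Perm(1)$, a convex polytope of dimension~$m+n-2$.
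The facets of the polytopes~$\BB^m_n$ and~$\JJ^m_n$ define in the same way a free resolution of the two-colored prop of morphisms of bialgebras.
\end{theorem}

The construction of~$\BB^m_n$ is easy to picture.
Place an $(m+1)$-gon and an $(n+1)$-gon in two transverse vertical planes of~$\R^3$.
Weights on their vertices define two tropical surfaces, which meet along a graph with $n$~inputs and $m$~outputs.
These graphs label the faces of a polytope which is combinatorially the shuffle.
Now move the vertices slightly out of their planes.
The intersection graphs still label the faces of a polytope, and for a generic move, the vertices of a graph can be deformed independently of each other.
Finally, a suitable choice of scales makes the polytope attached to a vertex depend only on its numbers of inputs and outputs.

Several ingredients have precedents.
Our polytopes are Minkowski sums of fibers, as in~\cite{BilleraSturmfels}, and are related to the summands of secondary polytopes that only record mixed cells~\cite{MichielsCools}.
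Multiplihedra were obtained from painted tropical complexes in~\cite{KerrPalcic}, and shuffles of associahedra were compared to pivot polytopes by a piecewise linear map in~\cite{PilaudPoullot}.
The idea of deriving a homotopy structure from the factorization of faces of secondary polytopes comes from~\cite{KapranovKontsevichSoibelman}; see~\cite[Prop.~5.2.14]{KapranovSoibelmanSoukhanov} for generic planar configurations.
Our independence statement is of the type found in scene analysis~\cite{Whiteley}, and its proof starts with a differentiation argument familiar from rigidity theory~\cite{Connelly}.
The homology computation follows the $\frac12$prop method of M.~Kontsevich, M.~Markl and A.~Voronov~\cite{Markl-resolution, MarklVoronov}.

The paper is divided into four sections.
Section~\ref{sec:preliminaries} fixes our conventions.
Section~\ref{sec:perturbed} constructs the perturbed shuffles and proves Theorem~\ref{thm:main}.
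Sections~\ref{sec:biassociahedra} and~\ref{sec:bimultiplihedra} prove Theorems~\ref{thm:bialgebras} and~\ref{thm:morphisms}.

\section{Preliminaries}
\label{sec:preliminaries}

We collect standard material on polytopes and shuffles (Section~\ref{subsec:polytopes}), free props (Section~\ref{subsec:props}), and semialgebraic sets (Section~\ref{subsec:large}).

\subsection{Polytopes and shuffles}
\label{subsec:polytopes}

See~\cite{Ziegler} for background.
We ignore the empty face, and write~$\PP^\omega$ for the face of a polytope~$\PP$ maximizing a linear form~$\omega$.
We have~$\PP^{\omega + \delta\eta} = (\PP^\omega)^\eta$ for small~$\delta > 0$.
For a Minkowski sum, $(\PP + \QQ)^\omega = \PP^\omega + \QQ^\omega$, and one face of the sum is contained in another if and only if the same holds in each summand.
The \defn{direction} of a polytope is the linear space parallel to its affine hull.
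A Minkowski sum of polytopes whose directions are in direct sum is affinely isomorphic to their Cartesian product.

\begin{definition}[\cite{Loday, Postnikov}]
The \defn{associahedron}~$\Asso(n) \subset \R^n$ is the Minkowski sum of the simplices~$\conv\{\be_i, \dots, \be_j\}$ for~$1 \le i \le j \le n$.
The \defn{anti-associahedron} is~$\Ossa(n) := -\Asso(n)$.
\end{definition}

The faces of~$\Asso(n)$ correspond to the \defn{Schr\"oder trees} with~$n+1$ leaves, that is, the rooted plane trees whose vertices have at least two children.
A vector~$h$ is in the relatively open normal cone of a tree when this tree can be drawn with each vertex strictly below its parent, and with the vertex separating the leaves~$j$ and~$j+1$ at altitude~$h_j$.
The same holds upside down for~$\Ossa(n)$.

\begin{definition}[\cite{ChapotonPilaud}]
The \defn{shuffle}~$\QQ_1 \star \dots \star \QQ_k$ is the Minkowski sum of~$\QQ_1 \times \dots \times \QQ_k$ and of the segments~$[\be_j, \be_{j'}]$ for all pairs of coordinates~$j, j'$ belonging to distinct factors.
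\end{definition}

Thus a relatively open normal cone of the shuffle is specified by a relatively open normal cone of each factor, and by the signs of~$h_j - h_{j'}$ for~$j, j'$ in distinct factors.
Up to translation, the permutahedron~$\Perm(m)$ is the shuffle of~$m$ points of~$\R^1$.
The multiplihedra, constrainahedra and step-one biassociahedra of~\cite{ChapotonPilaud} are~$\Perm(m) \star \Asso(n)$, $\Asso(m) \star \Asso(n)$ and~$\Ossa(m) \star \Asso(n)$.

\subsection{Free props}
\label{subsec:props}

Fix a commutative ring~$\Bbbk$.
See~\cite{Markl-resolution, MarklVoronov} for generalities on props.

\begin{definition}
A \defn{graph} of \defn{biarity}~$(m,n)$ is a finite directed acyclic graph with $m$~numbered output legs and $n$~numbered input legs, in which each vertex has a non-empty totally ordered set of outputs and a non-empty totally ordered set of inputs.
It may be disconnected, and an edge may join an input leg directly to an output leg.
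An edge joining two vertices is \defn{internal}.
\end{definition}

These graphs have no automorphisms, since any vertex is reached by a path from an input.
The component~$\M(m,n)$ of the free prop on the~$\xi^p_q$ is the free $\Bbbk$-module on the graphs of biarity~$(m,n)$ with no vertex of biarity~$(1,1)$.
A vertex of biarity~$(p,q)$ stands for~$\xi^p_q$ and has degree~$p+q-3$.
More precisely, a \defn{monomial} is such a graph together with an order on its vertices, and reordering multiplies it by the Koszul sign.
Any choice of elements~$\partial \xi^p_q \in \M(p,q)$ of degree~$p+q-4$ extends to a derivation, which substitutes~$\partial \xi^p_q$ in each vertex in turn, with the signs of the Leibniz rule.

The \defn{prop of bialgebras} is the quotient of the degree~$0$ part of~$\M$, which is freely generated by~$\mu := \xi^1_2$ and~$\Delta := \xi^2_1$, by the relations
\begin{equation}
\label{eq:bialgebra}
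\mu(\mu \otimes 1) = \mu(1 \otimes \mu),
\quad
(\Delta \otimes 1)\Delta = (1 \otimes \Delta)\Delta,
\quad
\Delta\mu = (\mu \otimes \mu)(1 \otimes \tau \otimes 1)(\Delta \otimes \Delta),
\end{equation}
where~$\tau$ is the transposition.

\begin{lemma}
\label{lem:finite}
There are finitely many graphs with no vertex of biarity~$(1,1)$ and with a given number~$w$ of directed paths from an input to an output.
\end{lemma}

\begin{proof}
Sweep the vertices in an order compatible with the edges, and count the paths from the inputs to the edges crossing the sweep line.
Passing a vertex~$v$ of biarity~$(p_v,q_v)$ increases this number by at least~$p_v-1$.
Hence~$\sum_v (p_v-1) \le w$, and symmetrically~$\sum_v (q_v-1) \le w$.
This bounds the number of vertices and their biarities, and the number of legs is at most~$2w$.
\end{proof}

\subsection{Large sets}
\label{subsec:large}

We will need parameters~$t_1 \ll \dots \ll t_L$, in the following precise sense.

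\begin{definition}
A set~$X \subseteq \R_{>0}^L$ is \defn{large} if
\[
\exists \tau_1 \; \forall t_1 > \tau_1 \; \exists \tau_2 \; \forall t_2 > \tau_2 \; \cdots \; \exists \tau_L \; \forall t_L > \tau_L, \quad (t_1, \dots, t_L) \in X.
\]
\end{definition}

\begin{lemma}
\label{lem:large}
\begin{enumerate}[(i)]
\item A finite intersection of large sets is large, and contains integer points.
\item The preimage of a large set by a projection forgetting some variables is large.
\item A non-zero polynomial has a constant non-zero sign on some large set.
Hence, in a finite partition of a large set into semialgebraic sets, exactly one part is large.
\end{enumerate}
\end{lemma}

\begin{proof}
All three points follow by induction on~$L$.
In~(iii), the sign is that of the leading coefficient for the lexicographic order in which~$t_L$ is the most significant variable.
The last claim holds since the parts are defined by the signs of finitely many polynomials.
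\end{proof}

Recall also the Tarski--Seidenberg theorem~\cite[Sect.~2.2]{BochnakCosteRoy}: a set defined from polynomial equations and inequalities by Boolean operations and quantifiers over real variables is semialgebraic.

\section{Perturbed shuffles}
\label{sec:perturbed}

In this section, we define networks (Section~\ref{subsec:networks}), produce them from point configurations (Section~\ref{subsec:admissible}), and show that they label the faces of a polytope (Section~\ref{subsec:networkPolytopes}).
We then study this polytope for flat (Section~\ref{subsec:flat}), generic (Section~\ref{subsec:generic}) and uniform (Section~\ref{subsec:uniform}) configurations.

\subsection{Networks}
\label{subsec:networks}

We first encode the list of factors of a shuffle.

\begin{definition}
A \defn{shape} is a disjoint union~$N = N_1 \sqcup \dots \sqcup N_k$ of finite totally ordered sets, called \defn{factors}, each with a type \defn{up}, \defn{down} or \defn{cut}.
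Up and down factors are \defn{tree factors}; they have at least~$\rho_i := 2$ elements.
A cut factor has at least~$\rho_i := 1$ and at most~$2$ elements.
We require that~$|N_i| > \rho_i$ for some~$i$, and we order~$N$ factor by factor.
The shuffle of~$N$ is~$\QQ(N) := \QQ_1 \star \dots \star \QQ_k$, where~$\QQ_i$ is~$\Ossa(|N_i|-2)$ for an up factor, $\Asso(|N_i|-2)$ for a down factor, and a point of~$\R^{|N_i|-1}$ for a cut factor.
\end{definition}

Two shapes with the same sequence of types and sizes are identified by the increasing bijection.

\begin{definition}
A \defn{selection} is a subset~$C \subseteq N$ such that all~$C_i := C \cap N_i$ are non-empty.
It is a \defn{strand} if~$|C_i| = \rho_i$ for all~$i$, and a \defn{node} if it strictly contains a strand.
A node is itself a shape, and its \defn{degree} is~$\deg C := \sum_i (|C_i| - \rho_i) - 1$.
\end{definition}

\begin{definition}
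For a strand~$E$ and~$j \in N_i \ssm E_i$, the sign~$\sigma(E,j)$ is positive if
\begin{itemize}
\item either~$N_i$ is an up factor and~$j$ lies between the two elements of~$E_i$,
\item or~$N_i$ is a down factor and~$j$ does not lie between the two elements of~$E_i$,
\item or~$N_i$ is a cut factor and~$j$ is larger than the element of~$E_i$,
\end{itemize}
and is negative otherwise.
A strand~$E$ contained in a node~$C$ is an \defn{input} (resp.~an \defn{output}) of~$C$ if~$\sigma(E,j)$ is positive (resp.~negative) for all~$j \in C \ssm E$.
\end{definition}

Concretely, an input of~$C$ takes the two extreme elements of each up factor of~$C$, two consecutive elements of each down factor, and the minimum of each cut factor.
An output takes two consecutive elements of each up factor, the two extreme elements of each down factor, and the maximum of each cut factor.

\begin{definition}
Let~$G$ be a set of nodes of~$N$.
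A strand \defn{starts} at~$C \in G$ if it is an output of~$C$, and at~$-\infty$ if it is an input of~$N$.
It \defn{ends} at~$C \in G$ if it is an input of~$C$, and at~$+\infty$ if it is an output of~$N$.
We say that~$G$ is a \defn{network} if
\begin{itemize}
\item each strand has either no start and no end, or exactly one start and one end, in which case it is an \defn{edge} of~$G$,
\item the resulting directed graph is acyclic.
\end{itemize}
\end{definition}

\begin{example}
\label{exm:22}
Let~$N = (012|012)$, where the first factor is up and the second is down.
Its inputs are~$(02|01)$ and~$(02|12)$, and its outputs are~$(01|02)$ and~$(12|02)$.
The networks
\[
\{(02|012), (012|02)\}
\qquad\text{and}\qquad
\{(012|01), (012|12), (01|012), (12|012)\}
\]
are the two sides of the last relation of~\eqref{eq:bialgebra}.
There is no other network with all nodes of degree~$0$: either both inputs end at~$(02|012)$, or they end at~$(012|01)$ and~$(012|12)$, and the rest is forced.
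\end{example}

\subsection{Admissible configurations}
\label{subsec:admissible}

Let~$V$ be the Euclidean space with an orthonormal basis consisting of a vector~$\be_i$ for each tree factor~$N_i$, and of a vertical vector~$\be_0$.
The \defn{altitude} of~$x \in V$ is~$\dotprod{\be_0}{x}$.
A \defn{configuration} is a family~$a = (a_j)_{j \in N}$ of points of~$V$.
The \defn{cell} of a selection~$C$ is the Minkowski sum
\[
\PP(C) := \sum_{i \in [k]} \conv\{a_j \mid j \in C_i\}.
\]

\begin{definition}
\label{def:flat}
A configuration is \defn{flat} if
\begin{itemize}
\item on an up (resp.~down) factor~$N_i$, we have~$a_j = s_j \be_i + r_j \be_0$, where~$s_j$ strictly increases with~$j$, and the slopes between consecutive points~$(s_j, r_j)$ strictly decrease (resp.~increase),
\item on a cut factor, we have~$a_j = r_j \be_0$, where~$r_j$ strictly increases with~$j$.
\end{itemize}
\end{definition}

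We only retain two properties of flat configurations.

\begin{definition}
A configuration is \defn{admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] For each strand~$E$, the vectors~$x$ such that~$j \mapsto \dotprod{a_j}{x}$ is constant on each~$E_i$ form a line, spanned by a vector~$u_E$ of altitude~$1$.
Moreover, $\dotprod{a_j - a_p}{u_E}$ is non-zero and has sign~$\sigma(E,j)$ for all~$p \in E_i$ and~$j \in N_i \ssm E_i$.
\item[(A2)] There is a \defn{sample}, that is, a finite set~$S \subset \PP(N)$ which meets the cell of a selection if and only if this selection is a node.
\end{itemize}
\end{definition}

\begin{proposition}
\label{prop:admissible}
Flat configurations are admissible.
If~$a$ is admissible with sample~$S$, then
\begin{enumerate}[(i)]
\item for any node~$C$, the cell~$\PP(C)$ is full-dimensional and~$S$ avoids its boundary,
\item the restriction~$a|_C$ to any node~$C$ is admissible, with sample~$S \cap \PP(C)$,
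\item any configuration close enough to~$a$ is admissible, with the same sample~$S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume~(A1), and let~$C$ strictly contain a strand~$E$.
A linear form which is constant on~$\PP(C)$ is a multiple of~$u_E$, and thus vanishes by the sign condition.
Hence~$\PP(C)$ is full-dimensional.
Its proper faces are cells of selections, which are not nodes for dimension reasons.
This proves~(i), and~(ii) is immediate.
For~(iii), note that~(A1) is an open condition, as are the conditions that a given point lies outside a cell or in its interior.

For a flat configuration, $u_E = \be_0 - \sum_i \kappa_i \be_i$, where~$\kappa_i$ is the slope of the chord~$E_i$.
Thus~$\dotprod{a_j - a_p}{u_E}$ is the height of~$a_j$ above the line of this chord for a tree factor, and is~$r_j - r_p$ for a cut factor.
This gives~(A1).
A selection which is not a node either is a strand, or has a single element in some tree factor~$N_i$.
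Its cell then lies in a hyperplane orthogonal to~$u_E$ or to~$\be_i$.
We get a sample by choosing a point outside these hyperplanes in the cell of each node.
\end{proof}

From now on, $a$ is an admissible configuration.

\begin{definition}
For~$\omega \in \R^N$ and~$x \in V$, let~$C(\omega,x)$ be the selection formed by the elements~$j$ which maximize~$\omega_j + \dotprod{a_j}{x}$ in their factor.
Let~$G(\omega)$ be the set of all nodes of the form~$C(\omega,x)$.
\end{definition}

Since the cell of a node is full-dimensional, each~$C \in G(\omega)$ is equal to~$C(\omega,x_C)$ for a unique point~$x_C$.

\begin{proposition}
\label{prop:network}
The set~$G(\omega)$ is a network, and it contains no other network.
\end{proposition}

\begin{proof}
Fix a strand~$E$.
By~(A1), the points~$x$ such that~$\omega_j + \dotprod{a_j}{x}$ is constant on each~$E_i$ form a line of direction~$u_E$, which we parametrize by the altitude~$z$.
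For~$p \in E_i$ and~$j \in N_i \ssm E_i$, the difference~$\omega_j - \omega_p + \dotprod{a_j - a_p}{x}$ is an affine function of~$z$ whose slope has sign~$\sigma(E,j)$.
Let~$z_j$ be its zero, and set
\[
z_- := \max\{z_j \mid \sigma(E,j) < 0\}
\qquad\text{and}\qquad
z_+ := \min\{z_j \mid \sigma(E,j) > 0\}.
\]
Here~$z_- = -\infty$ exactly when~$E$ is an input of~$N$, and~$z_+ = +\infty$ exactly when~$E$ is an output of~$N$.
We have~$E \subseteq C(\omega,x)$ if and only if~$x$ is on the line and~$z_- \le z \le z_+$, and then~$C(\omega,x) = E \cup \{j \mid z_j = z\}$.
This selection is a node with output~$E$ if and only if~$z = z_- < z_+$, and a node with input~$E$ if and only if~$z_- < z_+ = z$.
Hence~$E$ has exactly one start and one end if~$z_- < z_+$, and none otherwise.
As the altitude increases along the edges, $G(\omega)$ is a network.

Suppose that~$G \subsetneq G(\omega)$ is a network.
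Take~$C \in G(\omega) \ssm G$ with~$x_C$ of minimal altitude, and an input~$E$ of~$C$.
Then~$E$ starts at~$-\infty$ or at a node of~$G$, so that it has an end in~$G \cup \{+\infty\}$.
It thus has two ends in~$G(\omega) \cup \{+\infty\}$, a contradiction.
\end{proof}

The networks of the form~$G(\omega)$ are called \defn{regular}.
For a node~$C$ and~$\eta \in \R^N$, we write~$G_C(\eta)$ for the regular network of shape~$C$ defined by~$a|_C$ and~$\eta|_C$.

\subsection{Network polytopes}
\label{subsec:networkPolytopes}

Fix a sample~$S$.
We see~$\R^C$ as a coordinate subspace of~$\R^N$.

\begin{definition}
For a node~$C$ and a point~$y \in \PP(C)$, define
\begin{align*}
\FF_C(y) & := \Big\{ \lambda \in \R_{\ge 0}^C \;\Big|\; \sum_{j \in C_i} \lambda_j = 1 \text{ for all } i, \text{ and } \sum_{j \in C} \lambda_j a_j = y \Big\}, \\
D_C & := \Big\{ \lambda \in \R^C \;\Big|\; \sum_{j \in C_i} \lambda_j = 0 \text{ for all } i, \text{ and } \sum_{j \in C} \lambda_j a_j = 0 \Big\}.
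\end{align*}
The \defn{network polytope} of~$a|_C$ is the Minkowski sum
\[
\KK_C := \sum_{y \in S \cap \PP(C)} \FF_C(y).
\]
We abbreviate~$\KK_N$ and~$\FF_N(y)$ to~$\KK$ and~$\FF(y)$.
\end{definition}

\begin{proposition}
\label{prop:faces}
For any node~$C$, the polytope~$\KK_C$ has direction~$D_C$ and dimension~$\deg C$.
Moreover, for all~$\omega, \omega', \eta \in \R^N$,
\begin{enumerate}[(i)]
\item $\KK^\omega = \sum_{C \in G(\omega)} \KK_C$,
\item $\KK^{\omega'} \subseteq \KK^\omega$ if and only if each node of~$G(\omega')$ is contained in a node of~$G(\omega)$, and~$\KK^{\omega'} = \KK^\omega$ if and only if~$G(\omega') = G(\omega)$,
\item $G(\omega + \delta\eta) = \bigsqcup_{C \in G(\omega)} G_C(\eta)$ for small~$\delta > 0$.
\end{enumerate}
In particular, the faces of~$\KK$ are in bijection with the regular networks, and the normal fan of~$\KK$ does not depend on~$S$.
\end{proposition}

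\begin{proof}
A point~$y \in S \cap \PP(C)$ is interior to~$\PP(C)$, so that~$\FF_C(y)$ contains a point with support exactly~$C$.
Hence~$\FF_C(y)$ and~$\KK_C$ have direction~$D_C$.
As~$\PP(C)$ is full-dimensional, $\dim D_C = \sum_i (|C_i|-1) - \dim V = \deg C$.

Now fix~$y \in S$.
For any~$x \in V$ and~$\lambda \in \FF(y)$, we have
\[
\dotprod{\omega}{\lambda} + \dotprod{y}{x} = \sum_{j \in N} \lambda_j \big( \omega_j + \dotprod{a_j}{x} \big) \le \sum_{i \in [k]} \max_{j \in N_i} \big( \omega_j + \dotprod{a_j}{x} \big),
\]
with equality if and only if~$\lambda$ is supported in~$C(\omega,x)$.
By linear programming duality, equality holds for some~$x$ and~$\lambda$.
Then~$y$ lies in the cell of~$C(\omega,x)$, which is therefore a node.
Conversely, if~$C \in G(\omega)$ and~$y \in \PP(C)$, the inequality shows that~$\FF(y)^\omega = \FF_C(y)$, so that~$C$ is the union of the supports of the points of~$\FF(y)^\omega$.
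Hence~$y$ lies in the cell of a unique node~$C_\omega(y)$ of~$G(\omega)$, and summing over~$y$ gives~(i).

Since~$S$ meets the cell of every node, $G(\omega) = \{C_\omega(y) \mid y \in S\}$.
Moreover, $\KK^{\omega'} \subseteq \KK^\omega$ if and only if~$C_{\omega'}(y) \subseteq C_\omega(y)$ for all~$y \in S$.
This gives~(ii), because a node of~$G(\omega)$ containing~$C_{\omega'}(y)$ has~$y$ in its cell, and must be~$C_\omega(y)$.
Finally, (iii) follows by taking supports in~$\FF(y)^{\omega + \delta\eta} = \FF_{C_\omega(y)}(y)^\eta$.
The union is disjoint by the uniqueness of~$C_\omega(y)$.
\end{proof}

\begin{remark}
\label{rem:continuity}
The vertices of~$\FF(y)$ are the points~$\FF_C(y)$ for the nodes~$C$ of degree~$0$ whose cell contains~$y$.
As~$y$ avoids the boundaries of the cells, this set of nodes is locally constant in~$a$.
Hence, for a fixed sample, $\KK$ depends continuously on~$a$ for the Hausdorff distance.
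\end{remark}

\subsection{Flat configurations}
\label{subsec:flat}

The unperturbed case gives back the shuffles of~\cite{ChapotonPilaud}.

\begin{proposition}
\label{prop:flat}
The network polytope of a flat configuration is combinatorially equivalent to the shuffle~$\QQ(N)$.
\end{proposition}

\begin{proof}
Write~$x = z \be_0 + \sum_i x_i \be_i$.
The set~$C(\omega,x)_i$ only depends on~$x_i$ and~$z$ for a tree factor, and on~$z$ for a cut factor.
We describe it by a tree~$T_i$.

Let~$N_i$ be a down factor, and let~$J_\infty$ be the set of its two extreme elements.
For fixed~$z$, the sets~$C(\omega,x)_i$ are the faces of the upper hull of the points~$(s_j, \omega_j + z r_j)$.
For~$p < j < q$, since~$r$ is a strictly convex function of~$s$, the point~$j$ is weakly above the segment joining the points~$p$ and~$q$ if and only if~$z \le z_{pjq}(\omega)$, for a certain linear form~$z_{pjq}$.
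Set~$h_j(\omega) := \min_{p < j < q} z_{pjq}(\omega)$ for~$j \notin J_\infty$.
Then~$j$ is on the upper hull if and only if~$z \le h_j$, and is a corner of it if and only if~$z < h_j$.
The sets of size at least~$2$ obtained at altitude~$z$ are thus the sets
\[
\{p,q\} \cup \{p < j < q \mid h_j = z\}
\quad\text{for } p < q \text{ consecutive in } J(z) := J_\infty \cup \{j \mid h_j > z\}.
\]
Let~$T_i$ be the Schr\"oder tree drawn with altitudes~$h_j$ as in Section~\ref{subsec:polytopes}, with its root and leaves extended to infinity.
Label the regions of its complement by~$N_i$ from left to right, and label each vertex and each open edge by the set of its adjacent regions.
The sets above are then the labels of the vertices and edges of~$T_i$ which meet altitude~$z$.
Up factors are symmetric.
For a cut factor~$\{p < q\}$, the tree~$T_i$ is a vertical line with one vertex at altitude~$h_q(\omega) := (\omega_p - \omega_q)/(r_q - r_p)$, labeled by~$\{p\}$, $\{p,q\}$, $\{q\}$ from bottom to top.
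For a cut factor with one element, it is a line with no vertex.

Therefore, a node of~$G(\omega)$ is a choice of a vertex or an edge in each~$T_i$, not all edges, with a common altitude.
So~$G(\omega)$ is determined by the trees~$T_i$ and the comparisons between the altitudes of vertices of distinct trees.
Conversely, $G(\omega)$ displays the labels of all vertices, which determine the trees.
For each vertex of~$T_i$, it also displays the horizontal section of any other tree~$T_{i'}$ at the same altitude, which determines the comparisons.
We conclude that~$G(\omega) = G(\omega')$ if and only if~$h(\omega)$ and~$h(\omega')$ lie in the same relatively open normal cone of~$\QQ(N)$.

The map~$h$ is continuous.
It remains to find a continuous right inverse, since~$h$ then induces a bijection between the relatively open cones of the two normal fans which preserves the closure relations in both directions.
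This is clear for a cut factor, so consider a down factor with prescribed values~$h_j$.
For~$J \supseteq J_\infty$, let~$r^J \in \R^{N_i}$ list the values at the~$s_j$ of the piecewise linear interpolation of the points~$(s_j, r_j)_{j \in J}$.
It is a convex function of~$s$ whose corners are the elements of~$J \ssm J_\infty$, and~$r^J_j \ge r_j$ with equality exactly on~$J$.
Hence
\[
v(z) := z \, r^{J_\infty} + \int_z^\infty \big( r^{J_\infty} - r^{J(t)} \big) \, dt
\]
is a concave function of~$s$ whose corners are the~$j$ with~$h_j > z$.
The function~$v_j(z) - z r_j$ has piecewise derivative~$r_j^{J(z)} - r_j$.
It is thus equal to a constant~$\omega_j$ for~$z \le h_j$ (for all~$z$ if~$j \in J_\infty$), and strictly increases afterwards.
So~$v(z)$ is a concave majorant of~$\omega + zr$, which touches it exactly on~$J_\infty \cup \{j \mid z \le h_j\}$.
This set contains all corners of~$v(z)$, so that~$v(z)$ is the upper hull and~$h_j(\omega) = h_j$.
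Finally, $\omega$ depends continuously on the~$h_j$.
\end{proof}

\subsection{Generic configurations}
\label{subsec:generic}

For a flat configuration, the sum in Proposition~\ref{prop:faces}\,(i) need not be direct, and this is where the fiber products come from.
We now show that it becomes direct after a generic perturbation.
For a set~$G$ of nodes and any configuration~$a \in V^N$, consider the linear map
\[
\Phi_G(a) : \R^N \times (V \times \R^k)^G \to \prod_{C \in G} \R^C,
\qquad
\big( \omega, (x_C, c_C)_{C} \big) \mapsto \big( \omega_j + \dotprod{a_j}{x_C} - c_{C,i} \big)_{C \in G, \, j \in C_i}.
\]

\begin{definition}
A configuration~$a$ is \defn{generic} if, for every~$G$, the rank of~$\Phi_G(a)$ is maximal among all configurations.
\end{definition}

Choosing one minor for each~$G$, we see that the non-generic configurations are contained in the zero set of a non-zero polynomial.

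\begin{proposition}
\label{prop:product}
If~$a$ is admissible and generic, and~$G$ is a regular network, then the spaces~$D_C$ for~$C \in G$ are in direct sum.
Hence the face of~$G$ is affinely isomorphic to~$\prod_{C \in G} \KK_C$ and has dimension~$\sum_{C \in G} \deg C$.
For any regular networks~$G_C$ of the restrictions~$a|_C$, the product of the corresponding faces of the~$\KK_C$ is the face of~$\KK$ with network~$\bigsqcup_{C \in G} G_C$.
\end{proposition}

\begin{proof}
The orthogonal complement of the image of~$\Phi_G(a)$ is
\[
\Lambda := \Big\{ (\lambda^C)_{C \in G} \;\Big|\; \lambda^C \in D_C \text{ for all } C, \text{ and } \sum_{C \in G} \lambda^C = 0 \text{ in } \R^N \Big\}.
\]
We have to prove that~$\Lambda = 0$.
Write~$G = G(\omega)$.
The vector~$\omega$, the points~$x_C$ with~$C = C(\omega, x_C)$, and the maxima~$c_{C,i} := \max_{j \in N_i} (\omega_j + \dotprod{a_j}{x_C})$ form a vector~$v$ in the kernel of~$\Phi_G(a)$.

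Let~$b \in V^N$.
By genericity, $\Phi_G(a + tb)$ has constant rank for small~$t$.
Hence there is a smooth path~$v(t)$ in its kernel with~$v(0) = v$.
Differentiating~$\Phi_G(a+tb) \, v(t) = 0$ at~$t = 0$ shows that~$(\dotprod{b_j}{x_C})_{C \in G, \, j \in C}$ lies in the image of~$\Phi_G(a)$.
It is thus orthogonal to any~$\lambda \in \Lambda$.
As~$b$ is arbitrary, we obtain
\[
\sum_{C \in G} \lambda^C_j \, x_C = 0 \qquad\text{for all } \lambda \in \Lambda \text{ and } j \in N.
\]
The points~$x_C$ are pairwise distinct, so some linear form~$\ell$ takes pairwise distinct values on them.
By the last equation, $\Lambda$ is stable under the operator~$(\lambda^C)_C \mapsto (\ell(x_C) \, \lambda^C)_C$.
It is then stable under all polynomials in this operator, and in particular under the projection on the component of any single node~$C$.
But an element of~$\Lambda$ with at most one non-zero component vanishes, since its components sum to~$0$.
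Hence~$\Lambda = 0$.

The rest follows from Proposition~\ref{prop:faces}.
Indeed, as the sum is direct, a linear form~$\eta$ can be prescribed independently on each~$D_C$, and so we can achieve~$G_C(\eta) = G_C$ for all~$C$ simultaneously.
\end{proof}

\begin{example}
\label{exm:polygons}
Assume that~$\deg N = 2$ and that~$N \ssm \{j\}$ is a node for every~$j \in N$.
Then for~$a$ admissible and generic, $\KK$ is a polygon with~$|N|$ edges.
Indeed, the network of an edge has exactly one node of degree~$1$, which is of the form~$N \ssm \{j\}$.
This node belongs to~$G(\omega)$ if and only if~$\omega$ is a negative multiple of the $j$-th basis vector modulo~$D_N^\perp$, so it appears for exactly one face, which is an edge.
\end{example}

\subsection{Uniform configurations}
\label{subsec:uniform}

So far, two nodes of the same shape could give different polytopes~$\KK_C$.
We now remove this dependence, keeping track of orientations.

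Let~$B$ be the lexicographically first node of degree~$0$ contained in a node~$C$.
As~$D_B = 0$ and~$|C \ssm B| = \deg C$, the coordinate projection~$D_C \to \R^{C \ssm B}$ is an isomorphism.
We use it, with the order on~$C \ssm B$, to orient~$\KK_C$.
By Proposition~\ref{prop:product}, for a generic configuration, an order on the nodes of a regular network then orients its face.
Reordering the nodes changes this orientation by the Koszul sign for their degrees.

\begin{definition}
The \defn{profile} of an admissible generic configuration consists of its set of regular networks, and of the incidence sign in~$\KK$ of each facet, oriented by the lexicographic order on its nodes.
\end{definition}

By Proposition~\ref{prop:faces}\,(ii), the profile determines the face lattice of~$\KK$.
The incidence sign of a facet~$G(\omega) = \{C^1, \dots, C^r\}$ is the orientation of the basis of~$D_N$ formed by a vector~$\lambda$ with~$\dotprod{\omega}{\lambda} > 0$, followed by positive bases of~$D_{C^1}, \dots, D_{C^r}$.
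Moreover, a sample only needs one point for each node.
It thus follows from the Tarski--Seidenberg theorem that the admissible generic configurations with a given profile form a semialgebraic set.

We now parametrize configurations by~$t \in \R_{>0}^L$, where~$L := |N| \dim V$.
The \defn{main} coordinates of~$a_j$ are those called~$s_j$ and~$r_j$ in Definition~\ref{def:flat}, and the others are \defn{transverse}.
List first all main coordinates, by increasing~$j \in N$, with~$s_j$ before~$r_j$.
List then all transverse coordinates, by increasing~$j$, and for each~$j$ in the order of the basis of~$V$.
Give to the $l$-th coordinate of this list the value
\begin{itemize}
\item $-t_l$ if it is a coordinate~$r_j$ of an up factor,
\item $t_l$ if it is any other main coordinate,
\item $1/t_l$ if it is transverse.
\end{itemize}
Call~$a(t)$ the resulting configuration.
The point of this order is that the restriction of~$a(t)$ to a node~$C$ is the configuration of shape~$C$ given by a subsequence of~$t$.

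\begin{proposition}
\label{prop:uniform}
For each shape, there is a unique profile, called \defn{stable}, such that~$a(t)$ is admissible, generic, and has this profile for a large set of parameters~$t$.
Moreover, for a large set of parameters~$t$, the configuration~$a(t)$ is \defn{uniform}: its restriction to every node~$C$ is admissible, generic, and has the stable profile of the shape~$C$.
\end{proposition}

\begin{proof}
For a large set of main parameters, setting the transverse coordinates to~$0$ gives a flat configuration.
Indeed, $s_j$ is chosen after the previous points of its factor, and~$|r_j|$ is chosen after~$s_j$, so that each new slope can be assumed steeper than the previous one.
The transverse parameters are chosen last, so~$a(t)$ is admissible on a large set by Proposition~\ref{prop:admissible}.
It is generic on a large set by Lemma~\ref{lem:large}\,(iii), after clearing denominators.
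There are finitely many profiles, so Lemma~\ref{lem:large}\,(iii) gives the first claim.
The second follows by applying the first to each node, and using Lemma~\ref{lem:large}\,(i) and~(ii).
\end{proof}

\begin{definition}
The \defn{perturbed shuffle} of~$\QQ(N)$ is the network polytope of any uniform configuration of shape~$N$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The combinatorial type is determined by the stable profile, and the dimension is~$\deg N = \dim \QQ(N)$ by Propositions~\ref{prop:faces} and~\ref{prop:flat}.
The restrictions of a uniform configuration to its nodes are uniform.
Hence Propositions~\ref{prop:faces} and~\ref{prop:product} give~(1) and the product decomposition of~(2), where the node~$C$ carries the shuffle~$\QQ(C)$.

By the definition of large sets, we can fix integer main parameters which define a flat configuration~$a^\circ$, and for which~$a(t)$ is uniform for a large set of transverse parameters.
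Choose a rational sample~$S$ for~$a^\circ$.
Taking big integer transverse parameters gives rational uniform configurations arbitrarily close to~$a^\circ$, with sample~$S$.
Their network polytopes are rational, and satisfy~(3) by Remark~\ref{rem:continuity} and Proposition~\ref{prop:flat}.
\end{proof}

\begin{remark}
\label{rem:singleton}
A cut factor with one element belongs to all selections, and its point affects neither the regular networks nor the oriented spaces~$D_C$.
By Lemma~\ref{lem:large}\,(ii), deleting such a factor does not change the stable profile.
\end{remark}

\begin{remark}
The stable profile is computable.
By Proposition~\ref{prop:network}, a network~$G$ is regular if and only if the conditions~$C(\omega, x_C) = C$ for~$C \in G$ have a solution.
They are linear equations and strict inequalities in~$\omega$ and the~$x_C$.
One can solve them over the field of rational functions in~$t_1, \dots, t_L$, with signs given by the leading coefficients as in the proof of Lemma~\ref{lem:large}.
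We do not have a purely combinatorial rule for regularity.
\end{remark}

\section{Biassociahedra}
\label{sec:biassociahedra}

In this section, $N$ consists of an up factor~$\{0, \dots, m\}$ and a down factor~$\{0, \dots, n\}$, where~$m, n \ge 1$ and~$m+n \ge 3$.
Its perturbed shuffle is the polytope~$\BB^m_n$, of dimension~$m+n-3$.
We identify its faces with monomials (Section~\ref{subsec:monomials}), determine the facets labeled by trees (Section~\ref{subsec:treeFacets}), and compute the homology of the resulting differential (Section~\ref{subsec:homology}).

\subsection{Faces and monomials}
\label{subsec:monomials}

A node~$(I|J)$ with~$|I| = p+1$ and~$|J| = q+1$ has $p$~outputs and $q$~inputs, both ordered from left to right, and has degree~$p+q-3$.
A network thus defines a graph in the sense of Section~\ref{subsec:props}.

\begin{proposition}
\label{prop:paths}
In a network, there is exactly one directed path from each input to each output.
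Moreover, a network is determined by its graph.
\end{proposition}

\begin{proof}
Associate to a strand or node~$(I|J)$ the rectangle~$\conv I \times \conv J$.
The rectangle of a node is tiled by those of its inputs, and also by those of its outputs.
Hence the edges whose rectangle contains the square~$[i-1,i] \times [j-1,j]$ form a path from the $j$-th input to the $i$-th output.
Along any directed path, the first side of the rectangle weakly shrinks while the second weakly grows.
So all edges of any path from the $j$-th input to the $i$-th output contain this square, which proves uniqueness.
It follows that the rectangle of an edge is the union of the squares of the paths through it.
The graph thus determines the strands, and each node is the union of its inputs and outputs.
\end{proof}

Send the face of a regular network, oriented by an order on its nodes, to the monomial given by its graph with the same order.
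Both sides obey the same sign rule.
By Proposition~\ref{prop:paths}, this defines an injective degree preserving linear map
\[
\iota : C_*(\BB^m_n) \longrightarrow \M(m,n)
\]
on the cellular chains of~$\BB^m_n$, which sends the polytope itself to~$\xi^m_n$.

\begin{definition}
Let~$\partial$ be the derivation of~$\M$ such that~$\partial \xi^m_n$ is the image by~$\iota$ of the cellular boundary of~$\BB^m_n$.
\end{definition}

\begin{proposition}
\label{prop:differential}
The map~$\iota$ sends the cellular boundary to~$\partial$, and~$\partial^2 = 0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:product}, the face of~$G$ is the product of the~$\KK_C$ for~$C \in G$, so its boundary is given by the Leibniz rule.
Replacing~$\KK_C$ by one of its facets replaces the node~$C$ by the network of this facet, which is a substitution of graphs.
By uniformity, if~$C$ has biarity~$(p,q)$, then the facets of~$\KK_C$ have the same networks and signs as those of~$\BB^p_q$.
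This proves the first claim.
It follows that~$\partial^2$ vanishes on the generators, and thus everywhere since it is a derivation.
\end{proof}

\begin{example}
\label{exm:small}
By Example~\ref{exm:22}, the two vertices of the segment~$\BB^2_2$ are the two sides of the last relation of~\eqref{eq:bialgebra}.
By Example~\ref{exm:polygons}, $\BB^2_3$ and~$\BB^3_2$ are heptagons, as in~\cite{Markl-resolution}.
\end{example}

\subsection{Facets labeled by trees}
\label{subsec:treeFacets}

Call a vertex of a graph a \defn{product} if it has one output, a \defn{coproduct} if it has one input, and \defn{central} otherwise.

\begin{definition}
A \defn{half-tree} of biarity~$(m,n)$ is a graph of one of the following forms, with its legs numbered from left to right:
\begin{itemize}
\item if~$m = 1$ (resp.~$n = 1$), a plane tree of products (resp.~of coproducts),
\item if~$m, n \ge 2$, either a central vertex with possibly trivial trees of products grafted on its inputs and of coproducts grafted on its outputs, or a tree of products followed by a tree of coproducts, joined at their roots by a \defn{central edge}.
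\end{itemize}
\end{definition}

\begin{proposition}
\label{prop:treeFacets}
The graph of a facet of~$\BB^m_n$ is connected, and has~$2g+2$ vertices, where~$g$ is its first Betti number.
The graphs of the facets with~$g = 0$ are exactly the half-trees with two vertices.
\end{proposition}

\begin{proof}
The graph of a network is connected by Proposition~\ref{prop:paths}.
If it has~$\nu$ vertices, then it has~$\nu-1+g$ internal edges, so that the sum of the degrees of its nodes is
\[
2(\nu-1+g) + m + n - 3\nu = m + n - 2 + 2g - \nu.
\]
Hence a regular network labels a facet if and only if~$\nu = 2g+2$.

For~$g = 0$, we have two nodes, and one internal edge~$E$ going from a node~$C'$ to a node~$C$.
If~$C'$ had another output and~$C$ had another input, there would be no path from this input to this output.
By symmetry, assume that~$E$ is the only output of~$C'$.
All other edges are inputs or outputs of~$N$, so that
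\[
C' = (0, m \,|\, b, b+1, \dots, b')
\qquad\text{and}\qquad
C = (0, \dots, m \,|\, 0, \dots, b, b', \dots, n)
\]
for some~$b' \ge b+2$.
These networks are exactly the half-trees with two vertices whose lower vertex is a product.

It remains to see that they are all regular.
We have~$C \cup C' = N$ and~$C \cap C' = E$.
Set~$\omega_j := 0$ for~$j \in C'$, and~$\omega_j := -\dotprod{a_j - a_p}{u_E}$ for~$j \in C_i \ssm E_i$, where~$p \in E_i$.
As~$E$ is an input of~$C$, the latter values are negative, and so~$C(\omega, 0) = C'$.
As~$E$ is an output of~$C'$, we have~$\dotprod{a_j - a_p}{u_E} < 0$ for~$j \in C'_i \ssm E_i$, and so~$C(\omega, u_E) = C$.
Hence~$G(\omega) = \{C, C'\}$ by Proposition~\ref{prop:network}.
\end{proof}

\begin{corollary}
\label{coro:associahedra}
The faces of~$\BB^1_n$ (resp.~$\BB^n_1$) are labeled by all plane trees of products (resp.~of coproducts) with $n$~leaves.
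In particular, these polytopes are associahedra.
\end{corollary}

\begin{proof}
For~$m = 1$, every node has one output, so every network is a plane tree with leaves in their natural order.
All trees with two vertices are regular by Proposition~\ref{prop:treeFacets}.
Hence all trees are regular, by induction using Proposition~\ref{prop:product}.
The face order is given by contraction of edges, by Proposition~\ref{prop:faces}.
The other case is symmetric.
\end{proof}

\subsection{Homology}
\label{subsec:homology}

Let~$\chi$ be the number of internal edges minus the number of vertices of a graph.
Substituting a connected graph with first Betti number~$g$ in a vertex increases~$\chi$ by~$g$.
Hence~$\partial = \partial_0 + \partial_1 + \cdots$, where~$\partial_g$ increases~$\chi$ by~$g$, and~$\partial_0^2 = 0$.
By Proposition~\ref{prop:treeFacets}, $\partial_0 \xi^m_n$ is a signed sum of all half-trees with two vertices.
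These are the terms of the $\frac12$prop differential of~\cite{Markl-resolution, MarklVoronov}, where the next statement is proved in characteristic zero.
We include a proof which works over~$\Bbbk$ and does not depend on the signs.

\begin{proposition}
\label{prop:half}
The homology of~$(\M, \partial_0)$ vanishes in positive degrees.
\end{proposition}

\begin{proof}
The half-trees of biarity~$(m,n)$ span a subcomplex~$\HT^m_n$ for~$\partial_0$.
If~$m = 1$ or~$n = 1$, it is the cellular chain complex of a polytope by Corollary~\ref{coro:associahedra}, so it is homotopy equivalent to~$\Bbbk$ in degree~$0$.
If~$m, n \ge 2$, the half-trees with a central edge span a subcomplex of~$\HT^m_n$.
The component of~$\partial_0$ from the half-trees with a central vertex to those with a central edge splits the central vertex, and is a bijection up to signs.
So~$\HT^m_n$ is the cone of an isomorphism, and is contractible.

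Now consider any graph~$\Gamma$ of~$\M$.
Call an internal edge \defn{short} if it leaves a product or enters a coproduct, and call~$\Gamma$ \defn{reduced} if it has no short edge.
The products of~$\Gamma$ form maximal trees.
The only possible short edge joining such a tree to the rest of~$\Gamma$ is its root edge, which then enters a central vertex or the root of a maximal tree of coproducts.
The symmetric statement holds for coproducts.
Hence the connected components for the short edges are half-trees.
In a half-tree, there is a path from each input to each output.
Contracting each component to a vertex, whose inputs and outputs are ordered from left to right, therefore gives an acyclic graph, which is reduced.
Conversely, if we substitute half-trees in the vertices of a reduced graph, the short edges of the result are exactly the internal edges of these half-trees.
We obtain an isomorphism of complexes
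\[
(\M, \partial_0) \cong \bigoplus_{\Gamma \text{ reduced}} \; \bigotimes_{v \in \Gamma} \HT^{p_v}_{q_v},
\]
where~$(p_v,q_v)$ is the biarity of~$v$.
Each summand is homotopy equivalent to~$0$, or to~$\Bbbk$ in degree~$0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bialgebras}]
After Propositions~\ref{prop:paths}, \ref{prop:differential} and~\ref{prop:treeFacets} and Corollary~\ref{coro:associahedra}, it only remains to compute the homology.
By Proposition~\ref{prop:paths}, $\partial$ preserves the number of directed paths from each input to each output.
So by Lemma~\ref{lem:finite}, $\M(m,n)$ is a direct sum of subcomplexes of finite rank.
On each of them, $\chi$ defines a finite filtration whose associated graded differential is~$\partial_0$.
By Proposition~\ref{prop:half}, the homology of~$(\M, \partial)$ vanishes in positive degrees.

In degree~$0$, the homology is the free prop on~$\mu$ and~$\Delta$ modulo the ideal generated by~$\partial \xi^1_3$, $\partial \xi^3_1$ and~$\partial \xi^2_2$.
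Each of them is the difference of the two vertices of a segment.
By Corollary~\ref{coro:associahedra} and Example~\ref{exm:small}, these are the three relations~\eqref{eq:bialgebra}.
\end{proof}

\begin{remark}
The polytopes~$\BB^m_n$ may depend on the order chosen for the parameters in Section~\ref{subsec:uniform}, just as the differential of~\cite{Markl-resolution} depends on choices.
We do not claim that they are isomorphic in all dimensions to the cell complexes of~\cite{SU-matrads, SU-framed}.
\end{remark}

\section{Bimultiplihedra}
\label{sec:bimultiplihedra}

In this section, we add a cut factor~$\{\mathbf{0} < \mathbf{1}\}$ to the shape of Section~\ref{sec:biassociahedra}, and allow all~$m, n \ge 1$.
The perturbed shuffle is the polytope~$\JJ^m_n$, of dimension~$m+n-2$.
For instance, $\JJ^2_2$ is an octagon by Example~\ref{exm:polygons}.
We describe its faces by colored graphs (Section~\ref{subsec:colored}) and compute the corresponding homology (Section~\ref{subsec:homologyMorphisms}).

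\subsection{Colored graphs}
\label{subsec:colored}

Each strand now has a \defn{color}~$\mathbf{0}$ or~$\mathbf{1}$.
There are three kinds of nodes: $(I|J|\mathbf{0})$ and~$(I|J|\mathbf{1})$ have all their inputs and outputs of one color, while~$(I|J|\mathbf{01})$ has inputs of color~$\mathbf{0}$ and outputs of color~$\mathbf{1}$.

\begin{definition}
Let~$\MM$ be the free two-colored prop generated by a copy~$\xi^m_n[c]$ of~$\xi^m_n$ in each color~$c$, and by elements~$\varphi^m_n$ of degree~$m+n-2$ for~$m, n \ge 1$, with $n$~inputs of color~$\mathbf{0}$ and $m$~outputs of color~$\mathbf{1}$.
We write~$f := \varphi^1_1$, and call \defn{essential} the vertices which do not stand for~$f$.
\end{definition}

Proposition~\ref{prop:paths} and its proof hold without change for colored graphs, so the faces of~$\JJ^m_n$ are labeled by distinct monomials of~$\MM$.
Define~$\partial \varphi^m_n$ as the signed sum of the facets of~$\JJ^m_n$, and~$\partial \xi^m_n[c]$ as the copy of~$\partial \xi^m_n$ in color~$c$.
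By Remark~\ref{rem:singleton}, the proof of Proposition~\ref{prop:differential} applies again and gives~$\partial^2 = 0$.

\begin{proposition}
\label{prop:twoFacets}
For~$m+n \ge 3$, we have
\[
\partial \varphi^m_n = \pm \big( f^{\otimes m} \circ \xi^m_n[\mathbf{0}] - \xi^m_n[\mathbf{1}] \circ f^{\otimes n} \big) + R,
\]
where each monomial of~$R$ has at least two essential vertices, one of which is some~$\varphi^p_q$.
\end{proposition}

\begin{proof}
Let~$\omega$ be the basis vector of~$\R^N$ indexed by~$\mathbf{1}$.
Then~$C(-\omega, 0) = N \ssm \{\mathbf{1}\}$, and each output~$(i-1, i \,|\, 0, n \,|\, \mathbf{0})$ of this node can only end at~$(i-1, i \,|\, 0, n \,|\, \mathbf{01})$.
By Proposition~\ref{prop:network}, $G(-\omega)$ is the network of~$f^{\otimes m} \circ \xi^m_n[\mathbf{0}]$.
Similarly, $G(\omega)$ is the network of~$\xi^m_n[\mathbf{1}] \circ f^{\otimes n}$.
These two facets have the same oriented direction and maximize opposite linear forms, so their incidence signs are opposite.

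If a network has a single essential vertex, this vertex has biarity~$(m,n)$ and the colors force the positions of the vertices~$f$.
The network is then~$\{N\}$ or one of the two above.
Finally, consider a facet~$G(\omega')$ in which no essential vertex is a~$\varphi^p_q$.
Forgetting the cut factor in its essential nodes gives the regular network of~$\BB^m_n$ defined by the restriction of~$\omega'$, and does not change their degrees.
The corresponding face of~$\BB^m_n$ has dimension~$m+n-3$, so it is~$\BB^m_n$ itself.
Hence~$G(\omega')$ has a single essential vertex.
\end{proof}

\subsection{Homology}
\label{subsec:homologyMorphisms}

We conclude by comparing~$\MM$ with~$\M$.

\begin{proof}[Proof of Theorem~\ref{thm:morphisms}]
Let~$\pi : \MM \to \M$ forget the colors, and send~$\xi^m_n[c]$ to~$\xi^m_n$, $f$ to the identity, and all other~$\varphi^m_n$ to~$0$.
It commutes with~$\partial$ by Proposition~\ref{prop:twoFacets}.
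Fix a biarity and a coloring~$\gamma$ of the legs.
Then~$\pi$ maps the component~$\MM(\gamma)$ to the span~$\M(\gamma)$ of the graphs with no path from an input of color~$\mathbf{1}$ to an output of color~$\mathbf{0}$.
Since~$\partial$ preserves the number of paths from each input to each output, $\M(\gamma)$ is a direct summand of the complex~$\M$.
We claim that~$\pi : \MM(\gamma) \to \M(\gamma)$ is a quasi-isomorphism.

Filter both sides by the number of essential vertices.
By Lemma~\ref{lem:finite}, these filtrations are finite once the number of paths is fixed, so it suffices to consider the associated graded complexes.
The differential is then zero on~$\M(\gamma)$, and only involves the two explicit terms of Proposition~\ref{prop:twoFacets} on~$\MM(\gamma)$.
The latter complex therefore splits according to the graph~$\Gamma$ of~$\M(\gamma)$ obtained by erasing the colors and the vertices~$f$.

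To recover a colored graph from~$\Gamma$, we give to each vertex a state~$0$, $1$ or~$*$, according to whether it stands for~$\xi[\mathbf{0}]$, $\xi[\mathbf{1}]$ or~$\varphi$.
The states of the legs are given by~$\gamma$.
The color cannot decrease along an edge, and a vertex~$f$ is inserted exactly when it increases.
So the only condition is that each edge has its source in state~$0$ or its target in state~$1$.
Up to a shift and signs, the summand of~$\Gamma$ is thus the cellular chain complex of the cubical complex
\[
X_\Gamma := \big\{ y \in [0,1]^{\text{vertices of } \Gamma} \;\big|\; y_u = 0 \text{ or } y_v = 1 \text{ for each edge } u \to v \big\},
\]
where the values at the legs are fixed by~$\gamma$, and~$\pi$ is its augmentation.

Let~$U$ be the set of vertices with no path to an output of color~$\mathbf{0}$.
The indicator vector of~$U$ lies in~$X_\Gamma$ since~$\Gamma$ belongs to~$\M(\gamma)$, and all points of~$X_\Gamma$ vanish outside~$U$.
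Increase the coordinates of~$U$ to~$1$ one at a time, treating each vertex after its successors.
This stays in~$X_\Gamma$ and contracts it to a point, which proves the claim.

By Theorem~\ref{thm:bialgebras}, the homology of~$\MM$ thus vanishes in positive degrees.
As~$\JJ^1_2$ and~$\JJ^2_1$ are segments, Proposition~\ref{prop:twoFacets} gives
\[
\partial \varphi^1_2 = \pm \big( f \circ \mu[\mathbf{0}] - \mu[\mathbf{1}] \circ (f \otimes f) \big)
\qquad\text{and}\qquad
\partial \varphi^2_1 = \pm \big( (f \otimes f) \circ \Delta[\mathbf{0}] - \Delta[\mathbf{1}] \circ f \big).
\]
The other generators of degree~$1$ give the relations~\eqref{eq:bialgebra} in each color.
Hence the homology in degree~$0$ is the two-colored prop governing two bialgebras and a morphism~$f$ between them.
\end{proof}

\end{document}
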